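\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\str}{\mathbf{STR}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\capa}{\mathrm{cap}}

\title{Sampling Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an $O(m)$ time algorithm that finds a spanning tree whose average $\ell_p$-stretch is $O(\log^p n)$ for every fixed $p<1$. Both bounds are optimal. The fastest previous construction with this stretch took $O(m\log\log n)$ time and returned a Steiner tree. Our algorithm decomposes the graph top-down, and at each scale it reads only a random sample of the short edges. A counting argument shows that few of the ignored edges are cut. For $p=1$ and polynomially bounded lengths, we obtain the optimal average stretch $O(\log n)$ in $O(m+n\log^{O(1)}n)$ time. No nearly-linear time algorithm was known to achieve this stretch.
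\end{abstract}

\section{Introduction}

Many fast algorithms for linear systems and flows begin by computing a low-stretch spanning tree. Let $G=(V,E,l)$ be a connected multigraph with $n\ge 2$ vertices, $m$ edges and positive integer lengths. The stretch of an edge $e=uv$ in a spanning tree $T$ is
\[
\str_T(e)=\frac{d_T(u,v)}{l(e)},
\]
and its $\ell_p$-stretch is $\str_T^p(e)=(\str_T(e))^p$.

Cohen, Miller, Pachocki, Peng and Xu~\cite{CMPPX} sped up the construction of such trees by taking $p<1$ and by allowing Steiner trees that embed into $G$. Their main theorem gives every edge expected $\ell_p$-stretch $O((1-p)^{-2}\log^p n)$ in time $O((1-p)^{-1}m\log\log n)$. They left open whether the time can be reduced to $O(m)$, and whether the trees can be subgraphs of $G$. We achieve both at once for total stretch.

\begin{theorem}\label{thm:main}
In expected $O(m)$ time in the word RAM model, we can find a spanning tree $T$ of $G$ such that for every $t\ge2$, the expected number of edges with stretch at least $t\log n$ is $O(m\log^7t/t)$. In particular, for all $0<p<1$ simultaneously,
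\[
\E\Big[\sum_{e\in E}\str_T^p(e)\Big]=O\big((1-p)^{-8}\,m\log^p n\big).
\]
\end{theorem}

The dependence on $n$ is optimal: in a graph with $2n$ edges and girth $\Omega(\log n)$, half of the edges have stretch $\Omega(\log n)$ in any spanning tree. With different parameters, the same algorithm recovers the per-edge guarantee and running time of~\cite{CMPPX} without Steiner vertices.

\begin{theorem}\label{thm:edge}
For every fixed $0<p<1$, in expected $O(m\log\log n)$ time we can sample a spanning tree $T$ such that $\E[\str_T^p(e)]=O(\log^p n)$ for every edge $e$.
\end{theorem}

Our third result reaches the endpoint $p=1$. Its running time is linear as soon as the average degree exceeds a fixed power of $\log n$.

\begin{theorem}\label{thm:one}
If the lengths are at most $n^{O(1)}$, then in expected $O(m+n\log^{O(1)}n)$ time we can find a spanning tree $T$ such that $\sum_{e\in E}\str_T(e)=O(m\log n)$ with high probability.
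\end{theorem}

The statement one would most like is total stretch $O(m\log n)$ in $O(m)$ time on all graphs. We do not prove it: Theorem~\ref{thm:one} is superlinear on very sparse graphs and restricts the lengths. We also do not know how to obtain the per-edge guarantee in $O(m)$ time, and our dependence on $1-p$ is worse than that of~\cite{CMPPX}.

Section~\ref{sec:background} collects our tools, and Section~\ref{sec:overview} outlines the algorithms. Section~\ref{sec:split} gives one step of the decomposition. Section~\ref{sec:linear} uses it to prove Theorems~\ref{thm:main} and~\ref{thm:edge}, and Section~\ref{sec:one} proves Theorem~\ref{thm:one}.

\subsection{Related Works}

Alon et al.~\cite{AKPW} introduced low-stretch spanning trees and obtained average stretch $\exp(O(\sqrt{\log n\log\log n}))$. Polylogarithmic bounds followed~\cite{EEST,ABN}, and the petal decomposition of Abraham and Neiman~\cite{AN} gives $O(\log n\log\log n)$ in $O(m\log n\log\log n)$ time. Dorkofikis et al.~\cite{DHPRSZ} recently gave a simple nearly-linear time construction with stretch $O(\log^5n)$. Hajiaghayi~\cite{Haj} proved the optimal bound $O(\log n)$ with a polynomial time algorithm, and left nearly-linear time as a separate question. For tree metrics that need not be subgraphs, stretch $O(\log n)$ is due to Fakcharoenphol et al.~\cite{FRT}, and can be achieved in $O(m\log n)$ time~\cite{BGS}.

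We borrow from several of these works. Our petals are a variant of those in~\cite{AN}, and the geometric radii and random shifts come from~\cite{Bartal,MPX}. Contracting subtrees to their roots is in the spirit of~\cite{Madry}. Sampling edges around a spanning forest and then counting cuts goes back to~\cite{KKT,BK,FHHP}. Section~\ref{sec:one} owes the most to~\cite{Haj}. The recursion on protected paths, the doubling threshold on rates, and the separate accounting of near and far vertices are all from there, while doubly exponential volume thresholds go back to Seymour~\cite{Sey}. Our contribution in that section is a way of choosing petals that processes each vertex only polylogarithmically many times.

\subsection{Applications}

A spanning tree is embeddable in the sense of~\cite{CMPPX}. Theorem~\ref{thm:main} can therefore replace their construction wherever only the total $\ell_p$-stretch is used, as in the solver of~\cite{CKMPPRX}. Theorems~\ref{thm:main} and~\ref{thm:one} also bound weighted averages of stretch. Given weights $\omega_e\ge0$, we replace $e$ by $1+\lfloor m\omega_e/\sum_{e'}\omega_{e'}\rfloor$ parallel copies, which at most doubles $m$.

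\section{Background}\label{sec:background}

Logarithms are to base 2. We round lengths up to powers of two and multiply them by 16, which changes stretches by a factor of at most 2. Thus $l(e)=2^{c(e)}$ for an integer $c(e)\ge4$, the \emph{class} of $e$. Let $\Delta$ be the largest length. The word size is $w\ge\log(m\Delta)$, and a random word costs unit time.

\begin{fact}\label{fact:ds}
\begin{enumerate}
\item A minimum spanning tree can be found in expected $O(m)$ time~\cite{KKT}. Lowest common ancestor queries take constant time after linear preprocessing~\cite{HT}.
\item In a rooted tree with $n$ vertices, any $k$ operations that mark a vertex or find a nearest marked ancestor take $O(n+k)$ time~\cite{Wes}; see also~\cite{ASS}.
\item A set of $w^{O(1)}$ integers supports insertion, deletion and predecessor search in constant time~\cite{PT}.
\end{enumerate}
\end{fact}

By Part~3, we can group items by keys of size $O(w)$ in linear time. Dijkstra's algorithm also takes constant time per scanned arc when there are $w^{O(1)}$ distinct arc lengths. As in~\cite{KMP}, we keep one queue of tentative labels for each length, and we store only the heads of these queues in the set.

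\begin{fact}\label{fact:sample}
If $S$ contains each edge independently with probability $1/r$, then every fixed edge set $C$ satisfies $\E\exp(|C|/(2r)-|C\cap S|)\le1$.
\end{fact}

\begin{proof}
We have $\E e^{-|C\cap S|}=(1-(1-e^{-1})/r)^{|C|}\le e^{-|C|/(2r)}$.
\end{proof}

A \emph{potential} is a function $\phi$ on vertices with $|\phi(u)-\phi(v)|\le l(uv)$ on all edges, together with a rooted spanning forest in which $\phi(v)=\phi(u)+l(uv)$ whenever $u$ is the parent of $v$. The \emph{height} $f(v)$ is the length of the forest path from $v$ to its root. A vertex counts as its own ancestor. The \emph{detour} of a walk is twice the total length of its steps that do not go from a parent to its child.

Fix $0<\gamma\le1/2$, a vertex set $R$ closed under taking parents, and an \emph{apex} $q\in R$. For $v\in R$, let $g(v)$ be the maximum of $f(z)-\text{detour}/\gamma$ over all ancestors $z$ of $q$ and all walks in $R$ from $z$ to $v$. The \emph{petal} with threshold $\theta$ is $W_\theta=\{v\in R:g(v)\ge\theta\}$.

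\begin{lemma}\label{lem:petal}
\begin{enumerate}
\item If $uv$ is an edge in $R$, then $g(v)\ge g(u)-2l(uv)/\gamma$. Enlarging $R$ does not decrease $g$.
\item $R\setminus W_\theta$ is closed under taking parents.
\item Every $v\in W_\theta$ has a \emph{witness}: an ancestor $z$ of $q$ with $f(z)\ge\theta$, joined to $v$ by a walk in $W_\theta$ of length at most $\phi(v)-\phi(z)+\gamma(f(z)-\theta)$. Moreover $\phi(v)\ge\phi(z)-\gamma(f(z)-\theta)/2$.
\item An ancestor of $q$ lies in $W_\theta$ if and only if its height is at least $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts~1 and~2 follow by extending a walk by one step. For Part~3, take a walk attaining $g(v)$. Its prefixes have no larger detour, so it stays in $W_\theta$. A step from a parent to its child raises $\phi$ by the length of the step. Any other step of length $l$ lowers $\phi$ by at most $l$ and adds $2l$ to the detour. Summing over the steps gives both inequalities. The second one implies Part~4, since $\phi-f$ is constant on the ancestors of $q$.
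\end{proof}

When $0<\theta\le f(q)$, the ancestors of $q$ in $W_\theta$ form a shortest path, the \emph{stem}. It starts at the \emph{base} $b$ and ends at $q$. We write $b'$ for the parent of $b$, so $f(b')<\theta\le f(b)$. Dijkstra's algorithm lists the vertices in decreasing order of $g$ if we feed it the ancestors of $q$ one at a time. It finds $W_\theta$ while scanning only edges incident to $W_\theta$.

\section{Overview}\label{sec:overview}

Consider a top-down decomposition whose clusters at level $j$ have radius $O(2^j\log n)$. It can be made to cut an edge of length $2^{j-i}$ at level $j$ with probability $O(2^{-i})$. We call $i$ the \emph{age} of the edge. When $p<1$, this probability can be multiplied by any polynomial in $i$ at no asymptotic cost. We spend this slack on sampling. An edge of age $i$ takes part in a level with probability about $i^{-3}$, so it is read $O(1)$ times in expectation. A minimum spanning tree is always present, with its unsampled edges contracted.

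The sampled graph need not approximate distances, and a particular unsampled edge may be cut often. However, the partition cuts few edges of the minimum spanning tree, so it has a short description. A union bound over descriptions then shows that it cannot cut few sampled edges and many unsampled ones.

Obtaining a spanning tree is harder. Petal decompositions control radii by protecting shortest paths across many levels, while our graph gains edges at every level. We therefore use each stem immediately, by cutting its petal into a few cells. A cell remembers only two vertices, its \emph{root} and its \emph{target}. It promises to keep the target close to the root, and to keep all other vertices close up to a further factor of 2. This promise survives the arrival of new edges. Each level loses a factor of $1+O(1/\log n)$, and only $O(\log n)$ levels matter to any cluster.

For $p=1$ there is no such slack, and the rate at which a petal cuts edges must depend on the volume around its apex. We find heavy apexes by sampling and testing small balls. We arrange the order of removal so that each removed vertex gets closer to its new root by at least a $1/\log^{O(1)}n$ fraction of its height. This bounds the depth of the recursion.

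\section{Splitting a Cluster}\label{sec:split}

The routine in Figure~\ref{fig:split} partitions a graph $H$ with root $x$ and target $y$ into \emph{parts}. Each part has its own root and target, and the parts are joined in a tree by edges called \emph{connectors}. Its random radii have the form $Y=\rho Z+U$, where $\Pr[Z=k]=2^{-k-1}$ for $k\ge0$, and $U$ is independent and uniform in $\{0,\dots,\rho-1\}$. For every integer $k\geq 0$ they satisfy
\begin{equation}\label{eq:hazard}
\Pr[Y=k]\le\Pr[Y\ge k]/\rho.
\end{equation}

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{6in}
$\textsc{Split}(H,x,y,D,\rho)$, where all petals use $\gamma=1/16$.
\begin{enumerate}
\item Let $\phi=f=d_H(x,\cdot)$, with a shortest path tree as the forest. Set $R=V(H)$.
\item If $\phi(y)\ge0.3D$, draw a radius $Y$ and remove from $R$ the petal with apex $y$ and threshold $0.3D-Y$.
\item Draw a radius $Y_q$ for each $q$ with $\phi(q)\ge0.7D$. Visit these vertices in decreasing order of $Y_q$, breaking ties by index. If $q\in R$, remove the petal with apex $q$ and threshold $0.7D-Y_q$.
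\item Abort if any radius exceeds $D/50$.
\item For each petal $W$ with threshold $\theta$:
\begin{enumerate}
\item Group the stem into bands by the value of $\phi-\theta$. Band $-1$ is $[0,\rho)$, and band $s\ge0$ is $[2^s\rho,2^{s+1}\rho)$. Let $z_s$ be the first vertex of each nonempty band.
\item Set $\beta_{-1}=0$. For $s\ge0$, let $\beta_s$ be a uniform integer in $[2^s\rho/8,2^s\rho/4)$.
\item Put each $v\in W$ in the cell $s$ minimizing $\phi(z_s)-\beta_s+d_W(z_s,v)$, breaking ties by $s$. The root and target of a cell are its first and last stem vertices.
\item The connectors are $b'b$ and the stem edges between different cells.
\end{enumerate}
\item Return the nonempty cells and $H_0=R$. The root of $H_0$ is $x$. Its target is the vertex $b'$ of the petal from Step~2 if there is one, and $y$ otherwise.
\end{enumerate}
\end{minipage}}
\caption{One step of the decomposition}\label{fig:split}
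\end{figure}

A \emph{route} is a walk from $x$ that alternates between segments and connectors and visits each part at most once. Here a \emph{segment} is a shortest path inside a part that starts at the root of that part. It is \emph{protected} if it ends at the target.

\begin{lemma}\label{lem:split}
Let $H$ have positive integer lengths and radius at most $D$ about $x$. Let $\rho\ge8$ be a power of two with $D\ge100\rho$. The probability that \textsc{Split} does not abort and separates the endpoints of an edge $e$ is $O(l(e)/\rho)$. If it does not abort, then:
\begin{enumerate}
\item every part induces a graph of radius at most $3D/4$ about its root;
\item $H_0$ preserves distances from $x$, and contains all vertices within $D/4$ of $x$;
\item $y$ has a route of length $d_H(x,y)$ whose segments are all protected;
\item every $v\notin H_0$ has a route in which all segments except the first and last are protected, and whose length is at most $2d_H(x,v)+2\rho$ even when these two are counted twice.
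\end{enumerate}
If $H$ has $w^{O(1)}$ distinct lengths and $D\le 2^{O(w)}$, the expected running time is linear.
\end{lemma}

\begin{proof}
Suppose there is no abort. By Lemma~\ref{lem:petal}, all vertices of a petal have $\phi\ge\theta\ge0.28D$, and $H_0$ is closed under taking parents. This gives Part~2, and $H_0$ has radius less than $0.7D$. Thresholds do not decrease in the order of removal, and $\phi(b')<\theta$. Hence the vertex $b'$ of every petal stays in $H_0$.

A cell $s$ contains every shortest path in $W$ from $z_s$ to one of its members. So a nonempty cell contains $z_s$ and meets the stem in a subpath. Following the shortest path tree to $y$ now gives Part~3.

Let $v$ be in cell $s$, whose root is $x_s$. If the witness $z$ of $v$ is in band $s'$, then $\gamma(\phi(z)-\theta)\le\beta_{s'}+\rho$. Going from $z_{s'}$ through $z$ to $v$ shows that the minimum in Step~5(c) is at most $\phi(v)+\rho$. The distance from $x_s$ to $v$ inside the cell is therefore at most
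\begin{equation}\label{eq:cell}
\phi(z_s)-\phi(x_s)+d_W(z_s,v)\le\phi(v)-\phi(x_s)+\beta_s+\rho.
\end{equation}
The base is the first vertex of its band, so the minimum at $x_s$ is at most $\phi(x_s)$. This gives $2(\phi(z_s)-\phi(x_s))\le\beta_s$. Since $\phi(z_s)-\theta\ge4\beta_s$, we get $\phi(x_s)-\theta\ge3\beta_s$. Thus~\eqref{eq:cell} is at most $D-\theta+\rho\le3D/4$, which proves Part~1. For Part~4, go to $b'$, follow the stem to $x_s$, and then go to $v$. With the first and last segments doubled, the length is at most
\[
2\phi(b')+(\phi(x_s)-\phi(b'))+2(\phi(v)-\phi(x_s)+\beta_s+\rho)\le2\phi(v)+2\rho .
\]

Next we bound the probability of cutting an edge $e$ of length $l$. Steps~2 and~3 are well defined for all radii, so we analyze them without conditioning on Step~4. By Lemma~\ref{lem:petal}(1), Step~2 cuts $e$ for at most $32l$ values of $Y$, each of which has probability at most $1/\rho$.

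Suppose that both endpoints survive Step~2. Say that $q$ \emph{decides} $e$ if its petal is the first to contain an endpoint. Fix all radii other than $Y_q$. Increasing $Y_q$ moves $q$ earlier, leaves the petals still preceding it unchanged, and can only enlarge the set $R$ at its turn. So $q$ decides $e$ exactly when $Y_q\ge k$, for some $k\le\infty$. Its petal contains both endpoints when $Y_q\ge k+32l$. By~\eqref{eq:hazard}, the probability that $q$ decides and cuts $e$ is at most $32l/\rho$ times the probability that it decides $e$. The latter events are disjoint, so Step~3 contributes at most $32l/\rho$.

Finally, fix a petal containing $e$ and all its shifts except $\beta_s$, where $s\ge0$. Cell $s$ contains exactly one endpoint for at most $2l+1$ values of $\beta_s$. So Step~5 contributes at most $\sum_{s\ge0}8(2l+1)/(2^s\rho)=O(l/\rho)$.

The radii can be sorted in expected linear time by bucketing on $U$ and then on $Z$. All remaining work consists of runs of Dijkstra's algorithm, which scan each edge $O(1)$ times in total.
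\end{proof}

\section{Linear-Time Tree Construction}\label{sec:linear}

The algorithm takes a rooted spanning tree $T_0$, the \emph{base tree}, and an integer \emph{lifetime} $\tau(e)\ge0$ for each edge outside $T_0$. We choose these in Sections~\ref{sec:unsampled} and~\ref{sec:peredge}. Until then they are arbitrary.

\subsection{Live Edges and Pieces}

Let $J$ be the least integer with $2^J\ge32n\Delta$. Set $r_i=1$ for $0\le i\le10$, and $r_i=8^s$ for $10\cdot2^{s-1}<i\le10\cdot2^s$ and $s\ge1$. Then $r_i=\Theta((i+1)^3)$ and $\sum_{i>10}r_i2^{-i}\le1/32$.

For $e\in T_0$, let $N(e)$ count the edges of class $c(e)$ on the path from $e$ to the root. Draw a single uniform $\omega\in\{1,\dots,r_J\}$, and let $\tau(e)$ be the largest $i\le J$ such that $r_i$ divides $N(e)+\omega$. Then $\Pr[\tau(e)\ge i]=1/r_i$ for $i\le J$. Among any $r_i$ consecutive edges of one class on a path to the root, one has $\tau(e)\ge i$.

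For each endpoint $u$ of an edge $e\in E$, the lowest edge of $T_0$ above $u$ with class greater than $c(e)$, if it exists, is a \emph{guard} of $e$. The \emph{arrival levels} $a(e)$ are the least numbers satisfying
\[
a(e)\ge\min(J,c(e)+\tau(e)),\qquad a(e')\ge a(e)\ \text{ for every guard $e'$ of $e$}.
\]
They can be computed in $O(m)$ time. We find the guards with Fact~\ref{fact:ds}(2), marking edges in decreasing order of class, and then propagate $a$ in increasing order of class.

At level $j$, an edge is \emph{live} if $c(e)\le j\le a(e)$, and \emph{long} if $c(e)>j$. The \emph{pieces} of level $j$ are the components formed by the edges of $T_0$ with $a(e)<j$. Let $\dep_j(v)$ be the distance in $T_0$ from $v$ to the top vertex of its piece.

\begin{lemma}\label{lem:pieces}
\begin{enumerate}
\item $\dep_j(v)\le2^j/32$ for all $v$ and all $j\le J+1$.
\item If $e$ is live at level $j=c(e)+i$, then its endpoints have $\dep_j=O(r_i\,l(e))$.
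\item For any $\tau_0\ge0$,
$\sum_e(a(e)-c(e)+1)=O\big(m(\tau_0+1)+\sum_{e:\tau(e)>\tau_0}(\tau(e)+1)^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\le J$. An upward path inside a piece has no edges of class $j-10$ or more, and fewer than $r_{i'}$ edges of class $j-i'$ for each $i'>10$. This gives Part~1, where the case $j=J+1$ follows from the choice of $J$. In Part~2, the guards of $e$ are not inside pieces. So the path has no edge of class above $c(e)$, and its length is at most $\sum_{i'\ge i}r_{i'}2^{j-i'}=O(r_i\,l(e))$.

For Part~3, each $a(e')$ equals $\min(J,c(e)+\tau(e))$ for some edge $e$ from which $e'$ is reached by following zero or more guards. Edges of $T_0$ have at most one guard, other edges have at most two, and classes increase strictly along guards. So $e$ accounts for at most $2\tau(e)+1$ edges, each of which is live for at most $\tau(e)+1$ levels.
\end{proof}

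\subsection{The Top-Down Routine}

Let $\Lambda=\Theta(\log n)$ be a power of two that exceeds a sufficiently large constant times $\log n$, and let $D_j=\Lambda2^j$. We maintain a partition of $V$ into \emph{clusters}. Each cluster $X$ is a union of pieces and has a root $x\in X$ and a target $y\in X$.

We also maintain a set of \emph{links}. A link has two endpoints in the same cluster, a \emph{nominal length} $\nu$, and an underlying edge of $G$. It is live or long according to its underlying edge. To \emph{select} a link is to add its underlying edge to the output $T$.

The graph $H_X$ has the pieces of $X$ as its vertices. Each link $uv$ joins the pieces of $u$ and $v$, with length $\dep(u)+\nu(uv)+\dep(v)$ rounded up to $\log\Lambda+1$ significant bits. The rounding costs a factor of at most $1+1/\Lambda$ and leaves $w^{O(1)}$ distinct lengths. Writing $[u]$ for the piece of $u$, we define
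\[
\delta_X(u,v)=\dep(u)+d_{H_X}([u],[v])+\dep(v).
\]
The routine is given in Figure~\ref{fig:topdown}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{6in}
$T=\textsc{TopDown}(G,T_0,\tau)$.

Start with the single cluster $V$, any root and target, and no links. For $j=J,J-1,\dots,3$:
\begin{enumerate}
\item \emph{Refine.} Pass to the pieces of level $j$. Each edge $e$ with $a(e)=j$ and both endpoints in one cluster becomes a link with $\nu=l(e)$.
\item \emph{Prune.} In each cluster $X$, find a shortest path tree of $H_X$ from $[x]$ and discard the long links outside it. Visit the pieces $Z\ne[x]$, parents first. If no live link has an endpoint in $Z$, let $uz$ with $z\in Z$ be the link to its parent, and:
\begin{enumerate}
\item select $uz$, and make $Z$ a cluster of its own with root and target $z$;
\item replace every other link $z'v$ with $z'\in Z$ by a link $uv$ with the same underlying edge and nominal length $\nu(uz)+\nu(z'v)$;
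\item if the target of $X$ was in $Z$, move it to $u$.
\end{enumerate}
\item \emph{Split.} For $D=D_j,\frac34D_j,\frac9{16}D_j$, replace each cluster $X$ by the parts returned by $\textsc{Split}(H_X,[x],[y],D,2^j)$. Select the connectors and discard all links between parts. Each new root or target is the endpoint of the connector that defines it, or the old $x$ or $y$. Targets not determined in this way are arbitrary vertices of the target piece.
\end{enumerate}
\end{minipage}}
\caption{The top-down routine, which aborts if a call to \textsc{Split} aborts}\label{fig:topdown}
\end{figure}

\begin{lemma}\label{lem:run}
Refine and Prune each increase $\delta_X(x,v)$ by a factor of at most $1+1/\Lambda$ for the vertices $v$ that stay in $X$. After either step of level $j$ we have $\delta_X(x,v)\le D_j$. The routine aborts with probability at most $1/2$, and otherwise ends with singleton clusters. Given the arrival levels, its expected running time is $O(\sum_e(a(e)-c(e)+1))$.
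\end{lemma}

\begin{proof}
Consider Refine. The path in $T_0$ from $u$ to the top of its old piece passes through the top of each new piece that it meets. The edges between these pieces become links, and their unrounded lengths sum to $\dep_{j+1}(u)-\dep_j(u)$. So $\delta_X$ does not increase before rounding. In Prune, the shortest paths from $[x]$ survive with some runs of links merged. Before rounding, a merged link is no longer than the run it replaces.

By Lemmas~\ref{lem:split} and~\ref{lem:pieces}, we have $\delta_X(x,v)\le\frac{27}{64}D_{j+1}+2^{j+1}/16$ at the start of level $j$. This remains below $D_j$ after two factors of $1+1/\Lambda$. A piece removed by Prune has $\delta\le2^j/16$. Hence all calls to \textsc{Split} satisfy its hypotheses.

A call that draws a radius either aborts or creates a new cluster. So $O(n^2)$ radii are drawn in total, and each causes an abort with probability $2^{-\Omega(\Lambda)}$. At level 3 all pieces are single vertices and no edge is live, so Prune leaves only singletons.

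Let $N_j$ be the number of edges live at level $j$. After Prune, every piece of a cluster other than $[x]$ meets a live link, and the long links form a forest on the pieces. So $O(N_j)$ links remain. A cluster without links is a single piece and needs no work. We store the cluster of each piece at its top vertex, which we find with Fact~\ref{fact:ds}(2). Level $j$ then takes expected time $O(N_j+N_{j+1})$, and we skip the levels where this quantity is zero.
\end{proof}

\subsection{Distances in the Tree}

\begin{lemma}\label{lem:diam}
If \textsc{TopDown} does not abort, then $T$ is a spanning tree. At any time during level $j$, every cluster $X$ satisfies $d_T(x,v)\le8\delta_X(x,v)+2^{j-1}$ for all $v\in X$.
\end{lemma}

\begin{proof}
Each selection accompanies the creation of one cluster, so $T$ has at most $n-1$ edges. The distance bound implies that $T$ is connected, so it suffices to prove that bound.

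Call $V$ and the pieces removed by Prune \emph{fresh}. Every cluster descends from the most recent fresh cluster containing it. We use induction on the size of this fresh cluster, and consider only its descendants. A piece $Z$ removed from a descendant at level $j$ is a smaller fresh cluster, with $\delta_Z\le2^j/16$. By induction, all of $Z$ lies within distance $2^j$ of $z$ in $T$.

We claim that every link $uv$ whose underlying edge $e$ is in $T$ satisfies
\begin{equation}\label{eq:link}
d_T(u,v)\le2\nu(uv)-l(e).
\end{equation}
This is clear for a link created by Refine. Suppose that it holds for the link $uz$ selected when $Z$ is removed at level $j$. That link is long, so its underlying edge has length more than $2^j$. Therefore
\begin{equation}\label{eq:piece}
d_T(u,z')\le2\nu(uz)\qquad\text{for all }z'\in Z.
\end{equation}
The triangle inequality now gives~\eqref{eq:link} for the replacement links, which proves the claim.

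Fix $j$. Let $j'=j-\lceil\log(4n\Lambda)\rceil$ and $\eta=2D_{j'}$, so that $\eta n\le2^{j-1}$. Call a cluster \emph{$K$-good} if
\[
d_T(x,y)\le K\delta_X(x,y)+\eta|X|\quad\text{and}\quad d_T(x,v)\le2K\delta_X(x,v)+\eta|X|\ \text{ for all }v\in X.
\]
Links selected at levels $j'$ and below come from shortest path trees of radius at most $D_{j'}$. By~\eqref{eq:link} and~\eqref{eq:piece}, each cluster present at the start of level $j'$ is then connected by pairs at distance at most $\eta$ in $T$. So it is 2-good. If $j'<3$, we start instead from the final singletons.

We now go backwards in time. We show that if $K\ge2$ and the descendants produced by a step are $K$-good, then the cluster was $(1+16/\Lambda)K$-good before the step. For Refine this follows from Lemma~\ref{lem:run}. The same lemma handles the vertices that stay in $X$ during Prune. If $v$ is in a removed piece attached by $uz$, then
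\[
\delta_{\rm new}(x,u)+\nu(uz)\le(1+1/\Lambda)\,\delta_{\rm old}(x,v).
\]
Together with~\eqref{eq:piece}, this gives the bound for $v$. It also gives the stronger bound when $v=y$, because $u$ is then the new target.

For a call to \textsc{Split}, we follow the routes of Lemma~\ref{lem:split}. Each part is visited at most once, so the additive terms sum to at most $\eta|X|$. A connector costs at most $2\nu\le K\nu$. Its length in $H_X$ covers both $\nu$ and the depths of its endpoints, which occur in the values of $\delta$ for the adjacent segments. Parts~2 and~3 of the lemma thus handle $H_0$ and $y$ with no loss. For $v\notin H_0$, the first and last segments carry the factor $2K$, so two connector endpoints have their depths counted twice. Part~4 of the lemma gives
\[
d_T(x,v)\le2K\big(\delta_X(x,v)+2\cdot2^j\big)+\eta|X|,
\]
where $j$ here denotes the level of the call. This suffices because $\delta_X(x,v)\ge D/4\ge D_j/8$.

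There are $O(\log(n\Lambda))$ steps between levels $j'$ and $j$. By the choice of $\Lambda$, the value of $K$ stays below 4.
\end{proof}

An edge is \emph{separated at level $j$} if its endpoints are in one cluster at the start of that level and in different clusters at its end, with no abort up to that point.

\begin{lemma}\label{lem:sep}
In a run that does not abort, an edge separated at level $c(e)+i$ has stretch $O(2^i\log n)$. Given all lifetimes and $i\ge0$:
\begin{enumerate}
\item an edge live at level $c(e)+i$ is separated there with probability $O(r_i2^{-i})$;
\item an edge of $T_0$ is separated at level $c(e)+i$ or above with probability $O(r_i2^{-i})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stretch bound follows from Lemmas~\ref{lem:run} and~\ref{lem:diam}. A live edge inside a cluster is a link, and Prune does not separate it. Its length in $H_X$ is $O(r_i\,l(e))$ by Lemma~\ref{lem:pieces}, so Lemma~\ref{lem:split} gives Part~1. Above level $a(e)$, an edge of $T_0$ lies inside a piece. Summing Part~1 over the remaining levels gives Part~2.
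\end{proof}

\subsection{Edges Outside the Sample}\label{sec:unsampled}

Let $T_0$ be a minimum spanning tree. Give the other edges independent lifetimes with $\Pr[\tau(e)\ge i]=1/r_i$ for $i\le J$, and $\tau(e)\le J$.

\begin{lemma}\label{lem:count}
For every $i\ge0$, the expected number of edges $e$ separated at level $c(e)+i$ is $O(m(i+1)^72^{-i})$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:sep} handles the edges of $T_0$. Fix a class $k$, and let $j=k+i\le J$. Let $E_k$ be the edges of class $k$ outside $T_0$, and let $C\subseteq E_k$ be those separated at level $j$. The set $S\subseteq E_k$ of edges live at level $j$ contains each edge independently with probability $1/r_i$. By Lemma~\ref{lem:sep}, $\E|C\cap S|=O(|E_k|2^{-i})$.

We describe $C$ by three small sets. Let $T_{\le k}$ be the edges of $T_0$ with class at most $k$, and let $F\subseteq T_{\le k}$ be those separated at level $j$ or above. Extend $T_{\le k}\setminus F$ to a forest by a maximal set $A$ of edges of $E_k$ that lie inside clusters at the start of level $j$. Define $B$ in the same way for the end of level $j$. Then $C$ consists of the edges of $E_k$ whose endpoints are connected in $(T_{\le k}\setminus F)\cup A$ but not in $(T_{\le k}\setminus F)\cup B$. As $T_0$ is a minimum spanning tree, the endpoints of each edge of $E_k$ are connected in $T_{\le k}$. Hence $|A|,|B|\le|F|$. If the run has aborted by the end of level $j$, we take all these sets to be empty.

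Write $i_e=j-c(e)$. For every triple $\sigma=(F,A,B)$ with $F\subseteq T_{\le k}$ and $A,B\subseteq E_k$, let $C_\sigma$ be the set that it describes, and put
\[
\mu_\sigma=2^{-i(|A|+|B|)}\prod_{e\in F}2^{-i_e},\qquad \xi_\sigma=\frac{|C_\sigma|}{2r_i}-|C_\sigma\cap S|.
\]
Fact~\ref{fact:sample} gives $\E e^{\xi_\sigma}\le1$ for each fixed $\sigma$. For the random triple $\sigma^*$ produced by the run, Jensen's inequality therefore gives
\[
\E[\xi_{\sigma^*}+\ln\mu_{\sigma^*}]\le\ln\E\sum_\sigma\mu_\sigma e^{\xi_\sigma}\le\ln\sum_\sigma\mu_\sigma\le2\sum_{e:c(e)\le k}2^{-i_e}.
\]
We also have $\ln(1/\mu_{\sigma^*})\le3\sum_{e\in F}i_e$, and $\Pr[e\in F]=O(r_{i_e}2^{-i_e})$ by Lemma~\ref{lem:sep}. Combining these bounds,
\[
\E|C|=O\Big(r_i\sum_{e:c(e)\le k}(i_e+1)\,r_{i_e}2^{-i_e}\Big).
\]
Now sum over $k$ with $i$ fixed. Each edge contributes $O(r_i\sum_{i'\ge i}(i'+1)r_{i'}2^{-i'})=O((i+1)^72^{-i})$.
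\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We run \textsc{TopDown} with these choices, and restart with fresh randomness after an abort. This at most doubles the expected time and the expected counts. Every edge has $\E(\tau(e)+1)^2=O(\sum_i(i+1)/r_i)=O(1)$. So the expected time is $O(m)$ by Lemmas~\ref{lem:pieces} and~\ref{lem:run}.

By Lemma~\ref{lem:sep}, an edge of stretch at least $t\log n$ is separated at a level $c(e)+i$ with $i\ge\log t-O(1)$. Summing Lemma~\ref{lem:count} over these $i$ gives the tail bound. The $\ell_p$ bound follows from $\sum_{i\ge0}(i+1)^72^{-(1-p)i}=O((1-p)^{-8})$.
\end{proof}

\subsection{A Guarantee for Each Edge}\label{sec:peredge}

To protect individual edges, we keep each one live until its path in the base tree can protect it. We use the analysis of the AKPW tree in~\cite[Lemma~5.2]{CMPPX}, with parameter $\alpha=\Theta(\log^2n)$, and repeat that construction if its diameter bounds fail. In expected $O(m\log\log n)$ time it gives a spanning tree $T_0$ such that $\Pr[\str_{T_0}(e)>\alpha^{s+1}]=O(\log^{-s}n)$ for every edge $e$ and every integer $s\ge1$.

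\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Use this base tree, and restart \textsc{TopDown} after an abort. For $e\notin T_0$ let $s_e=\max(1,\str_{T_0}(e))$, and set
\[
\tau(e)=\Big\lceil\frac{2\log(s_e\log^3n)}{1-p}\Big\rceil.
\]
Let $\tau_0=O(\log\log n)$ be the value of this expression at $s_e=\alpha^2$. In Lemma~\ref{lem:pieces}(3), each edge outside $T_0$ then contributes $\sum_{s\ge1}O((s\log\log n)^2\log^{-s}n)=O(1)$ to the last sum in expectation. Edges of $T_0$ contribute $O(1)$ as before. So the expected time is $O(m\log\log n)$.

Now fix $T_0$. If $e\in T_0$ or $0\le i\le\tau(e)$, then $e$ is separated at level $c(e)+i$ with probability $O(r_i2^{-i})$. Otherwise, it is separated there only if some edge of its path in $T_0$ is separated at that level or above. We apply Lemma~\ref{lem:sep}(2) to these edges, whose total length is at most $s_el(e)$. Those of length at least $l(e)/n$ contribute $O((i+\log n)^3s_e2^{-i})$. There are fewer than $n$ shorter ones, and each contributes $O((i+\log n)^32^{-i}/n)$. Since $i>\tau(e)$, we have $s_e\log^3n\le2^{(1-p)i/2}$. In all cases the probability is thus $O((i+1)^32^{-(1+p)i/2})$. Multiplying by $O(2^{ip}\log^pn)$ and summing over $i\ge0$ gives $O(\log^pn)$. Separation below level $c(e)$ gives stretch $O(\log n)$.
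\end{proof}

\section{Optimal $\ell_1$-Stretch}\label{sec:one}

Let $L=\log(m\Delta)$. We first obtain total stretch $O(mL)$ in time $mL^{O(1)}$, and then sparsify. The volume $\vol(X)$ of a vertex set is the sum of its degrees in $G$. We write $B_R(v,r)$ for the ball of radius $r$ about $v$ in $G[R]$.

\subsection{Protected Paths}

An \emph{instance} is a connected vertex set $X$ together with a shortest path $P$ of $G[X]$ that starts at a vertex $x$. The first instance is $V$ with a path consisting of one vertex. Let $s(u)$ be the distance from $x$ to $u\in P$, and define
\[
\phi(v)=\min_{u\in P}\big(s(u)/2+d_X(u,v)\big).
\]
This is a potential, with a shortest path forest rooted at the vertices of $P$. If $\pi(v)$ is the root of $v$, then $\phi(v)=s(\pi(v))/2+f(v)$.

Starting from $R=X$, we remove petals with $\gamma=1/2$ until only $P$ remains. Each petal has a \emph{scale} $h$ such that $h\le f(q)\le25h$ and $h/4\le\theta\le h/2$. We add the edges of $P$ and all the edges $b'b$ to $T$. Each petal $W$ then becomes an instance, with its stem as the path. Let $\phi_W$ be the potential of that instance.

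\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item For $u,v\in X$, we have $f(u)\le3(f(v)+d_X(u,v))$.
\item If $v$ is in a petal $W\subseteq R$ of scale $h$, then $f(v)\ge h/12$, $d_R(q,v)\le3f(v)+25h$, and $\phi_W(v)\le\min(\phi(v)-h/4,\,200f(v))$. In particular, petals avoid $P$.
\item $T$ is a spanning tree, and every edge $uv$ of $G[X]$ has $d_T(u,v)=O(f(u)+l(uv))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u'\in P$ be nearest to $u$, at distance $d$. Then $f(u)\le d+(s(u')-s(\pi(u)))/2$. As $P$ is a shortest path, $s(u')-s(\pi(u))\le d+f(u)$. So $f(u)\le3d$, which implies Part~1.

For Part~2, let $z$ be the witness of $v$ and let $d$ be the length of its walk. Put $c=(f(z)-\theta)/2$, so that $d\le\phi(v)-\phi(z)+c$. Since $s(\pi(v))-s(\pi(z))\le f(v)+d+f(z)$, this gives $d+\theta\le3f(v)$. The first two claims follow. Next, $\phi_W(v)\le(f(z)-f(b))/2+d$, which is at most $12.5h+3f(v)\le200f(v)$. Substituting the first bound on $d$ instead gives
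\begin{equation}\label{eq:child}
\phi_W(v)\le\phi(v)-\phi(b)+(f(b)-\theta)/2\le\phi(v)-\theta.
\end{equation}

Each petal is attached by one edge to a vertex that is removed later or lies on $P$. By induction, $T$ is a tree on $X$. Let $\pi'(v)$ be the first vertex of $P$ on the path in $T$ from $v$ to $x$. We claim that
\[
d_T(x,v)\le2\phi(v)\qquad\text{and}\qquad d_X(v,\pi'(v))\le\tfrac53\big(\phi(v)-\phi(\pi'(v))\big).
\]
Both hold on $P$. We use induction on $|X|$, and within $X$ on the reverse order of removal. For $v\in W$, inequality~\eqref{eq:child} and $f(b)-\theta\le l(b'b)$ give
\[
d_T(x,v)\le2\phi(b')+l(b'b)+2\phi_W(v)\le2\phi(v).
\]
Also $\phi(z)-\phi(b')\ge2c$ and $\phi(v)\ge\phi(z)-c/2$, so $c\le\frac23(\phi(v)-\phi(b'))$. Hence $d_X(v,b')\le\phi(v)-\phi(b')+c\le\frac53(\phi(v)-\phi(b'))$. Since $\pi'(v)=\pi'(b')$, the claim follows.

Let $\sigma=s(\pi(v))-s(\pi'(v))$. The second inequality of the claim gives $f(v)+\sigma/2\ge0$ and $\sigma\le f(v)+\frac53(f(v)+\sigma/2)$. So $|\sigma|\le16f(v)$. The first gives $d_T(v,\pi'(v))\le2f(v)+\sigma$, and thus $d_T(v,\pi(v))\le34f(v)$. For an edge $uv$, the vertices $\pi(u)$ and $\pi(v)$ are within $f(u)+l(uv)+f(v)$ of each other along $P$. Part~3 now follows from Part~1.
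\end{proof}

\subsection{Choosing Petals by Sampling}

For a petal $W_\theta\subseteq R$ of scale $h$, define
\[
\partial(\theta)=\sum_{\substack{uv\in E\\u\in W_\theta,\ v\in R\setminus W_\theta}}\frac{f(u)}{l(uv)},\qquad
\Phi(\theta)=\sum_{u\in W_\theta}\deg(u)\frac{f(u)}h .
\]
Every edge is either cut by exactly one petal, or has both endpoints on the path of some instance and so has stretch at most 1. By Lemma~\ref{lem:geom}(3), the total stretch is $O(m+\sum\partial(\theta))$, where the sum runs over all petals. We choose them as in Figure~\ref{fig:carve}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{6in}
$\textsc{Carve}(X,P)$, where $C$ is a large constant.

Set $R=X$ and $M=\vol(X)$. Let $\kappa$ be the largest power of two that is at most $(n\Delta)^{-3}$. While $R\ne P$:
\begin{enumerate}
\item For each power of two $h\in[1,n\Delta]$ such that $\lambda=\kappa h^3\ge1$:
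\begin{enumerate}
\item If $2^\lambda\ge M$, let all vertices of $X$ be candidates. Otherwise draw $\lceil C2^\lambda L\rceil$ candidates from $X$, independently and in proportion to degree.
\item For each candidate $q$ in turn, test whether $q\in R$, $h\le f(q)\le25h$ and $\vol(B_R(q,h/8))\ge M2^{-\lambda}$. If so, remove the petal with apex $q$ and the largest $\theta\in[h/4,h/2]$ such that
\[
\partial(\theta)\le400\big(\lambda\Phi(\theta)+\Phi(\theta)^2/M\big).
\]
\end{enumerate}
\item Double $\kappa$.
\end{enumerate}
\end{minipage}}
\caption{Removing the petals of one instance}\label{fig:carve}
\end{figure}

\begin{lemma}\label{lem:grow}
The petal in Step~1(b) exists, contains $B_R(q,h/8)$, and satisfies
\[
\partial(\theta)=O\Big(\sum_{u\in W_\theta}\deg(u)\,\lambda\,(f(u)/h)^2\Big).
\]
\end{lemma}

\begin{proof}
A walk from $q$ of length at most $h/8$ has detour at most $h/4$, so $W_{h/2}$ contains the ball. The contribution $\Phi_0$ of this ball to $\Phi$ is at least $M2^{-\lambda}/12$. Define the continuous function
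\[
\Psi(\theta)=\Phi_0+\sum_{u\in W_\theta}\ \sum_{uv\in E,\ v\in R}\frac{f(u)}h\min\Big(1,\frac{g(u)-\theta}{4l(uv)}\Big).
\]
Then $\Psi\le2\Phi$. By Lemma~\ref{lem:petal}(1), $-\Psi'\ge\partial/(4h)$ at all but finitely many points. If no threshold satisfied the rule, we would have $-\Psi'\ge(25/h)(\lambda\Psi+\Psi^2/M)$ throughout $[h/4,h/2]$. This would give the contradiction
\[
\frac h4\le\frac h{25}\int_{\Phi_0}^\infty\frac{dt}{\lambda t+t^2/M}\le\frac h{25}\Big(\frac{\ln(12\cdot2^\lambda)}\lambda+1\Big)\le\frac h5 .
\]
The bound on $\partial$ follows from $f(u)/h\ge1/12$ and the Cauchy--Schwarz inequality, which gives $\Phi^2/M\le\sum_u\deg(u)(f(u)/h)^2$.
\end{proof}

For $v\notin P$, let $h_v$ be the power of two with $4h_v\le f(v)<8h_v$. Just before the petal containing $v$ is removed, define the inner and outer volumes
\[
I_v=\vol(B_R(v,f(v)/128)),\qquad O_v=\vol(B_R(v,1000f(v))).
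\]

\begin{lemma}\label{lem:light}
Whenever a vertex $v$ is removed, $\kappa h_v^3\le2+2\log M$. With probability $1-2^{-\Omega(CL)}$, at every removal we also have $\kappa h_v^3<2$ or $I_v<M2^{-\kappa h_v^3/2}$.
\end{lemma}

\begin{proof}
If $\kappa h_v^3\ge2$, then $v$ survived the pass with scale $h_v$ and $\lambda=\kappa h_v^3/2$ in the previous iteration. If that pass had $2^\lambda\ge M$, it would have removed $v$, since $v$ itself passes the test. This proves the first claim.

Otherwise the pass used random candidates. Suppose that $v\in R$ and $\vol(B_R(v,h_v/16))\ge M2^{-\lambda}$ at some point of the pass. The next candidate $q$ lies in this ball with probability at least $2^{-\lambda}$. In that case $h_v\le f(q)\le25h_v$ by Lemma~\ref{lem:geom}(1), and $B_R(q,h_v/8)$ contains the ball around $v$. So $q$ passes the test and its petal removes $v$. Balls only shrink. Hence the probability that $v$ survives the pass with a ball of this volume is at most $e^{-CL}$. There are at most $n$ instances, $n$ vertices and $O(L^2)$ passes per instance, so a union bound finishes the proof.
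\end{proof}

\subsection{Charging the Cuts}

\begin{lemma}\label{lem:tele}
Fix a vertex $v$, and consider the successive petals that contain it during the recursion. Summing over these petals,
\[
\sum\frac h{f(v)}\Big(1+\log\frac{O_v}{I_v}\Big)=O(L).
\]
\end{lemma}

\begin{proof}
Let $h_a,f_a,\phi_a,I_a,O_a$ be the values at the $a$th petal. Lemma~\ref{lem:geom}(2) gives $\phi_{a+1}\le\min(\phi_a-h_a/4,\,200f_a)$, and we always have $0\le f_a\le\phi_a$. Group the indices by $k=\lfloor\log f_a\rfloor$. There are $O(L)$ groups. The first index in a group has $h_a\le12f_a$, and after it the potential is $O(2^k)$. Each later index in the group lowers the potential by at least $h_a/4$. Hence $\sum h_a/f_a=O(1)$ within a group.

If $f_{a'}\le f_a/10^6$, then $a'>a$, since otherwise $f_a\le\phi_a\le200f_{a'}$. The sets $R$ are nested, so the outer ball of $a'$ lies in the inner ball of $a$, and $O_{a'}\le I_a$. From each group, pick the index maximizing $O_a/I_a$. Over the groups in one residue class modulo 21, the logarithms of these ratios telescope to at most $\log(2m)$.
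\end{proof}

\begin{lemma}\label{lem:near}
The recursion takes $mL^{O(1)}$ time. With probability $1-2^{-\Omega(CL)}$, its tree has total stretch $O(mL)$.
\end{lemma}

\begin{proof}
Assume the event of Lemma~\ref{lem:light}. By Lemma~\ref{lem:grow}, it suffices to charge $\lambda(f(v)/h)^2$ to each unit of volume at each vertex $v$ of a petal $W$. Call $v$ \emph{far} if $h_v\ge2h$, and \emph{near} otherwise. By Lemma~\ref{lem:geom}(2), the outer ball of any $v\in W$ contains $B_R(q,h/8)$ and all near vertices of $W$.

If $v$ is far, then $\kappa h_v^3\ge8\lambda\ge8$. So $I_v<M2^{-\kappa h_v^3/2}$, while $O_v\ge M2^{-\lambda}$. Hence $\log(O_v/I_v)\ge\frac38\kappa h_v^3$, and the charge is
\[
\kappa h f(v)^2=O\Big(\frac h{f(v)}\log\frac{O_v}{I_v}\Big).
\]
By Lemma~\ref{lem:tele}, the far charges sum to $O(mL)$.

If $v$ is near, then $f(v)=\Theta(h)$, and the charge is $O(\kappa h_v^3)=O(1+\log(M/I_v))$. Let $N$ be the volume of the near vertices of $W$. Since $N\le O_v$,
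\[
\log(M/I_v)\le\log(O_v/I_v)+\log(M/N).
\]
Lemma~\ref{lem:tele} pays for the constant and for the first term. As in~\cite{Haj}, we sum the second term over the near vertices:
\[
N\log\frac MN\le\vol(W)\log\frac M{\vol(W)}+2\big(\vol(W)-N\big).
\]
The last term is twice the far volume. Each unit of far volume has charge at least 1, so these terms sum to $O(mL)$. The terms $\log(M/\vol(W))$ telescope along the instances containing any one vertex, so they contribute at most $2m\log(2m)$ in total.

It remains to bound the running time, for which we make no assumption on the samples. Every petal has $\kappa h^3\ge1$, while its vertices have $\kappa h_v^3=O(L)$. So $h/f(v)=\Omega(L^{-1/3})$. By Lemma~\ref{lem:tele}, each vertex is in $O(L^{4/3})$ instances. An instance makes $O(L^2)$ passes. We test a candidate by running Dijkstra's algorithm until the radius exceeds $h/8$ or the settled volume reaches $M2^{-\lambda}$, without scanning the edges of the last vertex. The tests of one pass thus take $ML^{O(1)}$ time. To remove a petal $W$, we lower $\theta$ from $h/2$ and maintain $\partial$ and $\Phi$ as vertices enter. This takes $O(L\vol(W))$ time.
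\end{proof}

\subsection{Sparsifying the Input}

Give each edge capacity $1/l(e)$. For a spanning tree $T$ and $e'\in T$, let $U_{e'}$ be one side of $T-e'$, and let $\capa_G(U)$ be the capacity of the cut defined by $U$. Then
\begin{equation}\label{eq:cuts}
\sum_{e\in E}\str_T(e)=\sum_{e'\in T}l(e')\,\capa_G(U_{e'}).
\end{equation}
So a one-sided cut sparsifier suffices, and we can build one by uniform sampling.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
If $m\le n\log n$, apply Lemma~\ref{lem:near} to $G$. Otherwise, let $r=\Theta(m/(n\log n))$ be a power of two with $r\ge1$, and let $T_0$ be a minimum spanning tree. Let $S$ contain each edge independently with probability $1/r$. The multigraph $H$ consists of $S$ and $\lceil\log n\rceil$ copies of each edge of $T_0$. It has $O(n\log n)$ edges with high probability.

For a class $k$ and a set $F$ of edges of $T_0$ with class at most $k$, let $C_k(F)$ be the edges of class $k$ whose paths in $T_0$ contain an odd number of edges of $F$. Fix a large constant $c$. By Fact~\ref{fact:sample} and Markov's inequality,
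\[
|C_k(F)|\le2r\big(|C_k(F)\cap S|+c|F|\ln n\big)
\]
fails with probability at most $n^{-c|F|}$. It cannot fail when $F$ is empty. There are $O(\log n)$ classes and at most $n^{|F|}$ sets of each size, so with high probability it holds for all $k$ and $F$.

Given a cut $U$, let $F_k$ be the edges of $T_0$ with class at most $k$ that cross it. The edges of class $k$ that cross $U$ are exactly $C_k(F_k)$. Multiply the inequality by $2^{-k}$ and sum over $k$. Since $\sum_k2^{-k}|F_k|\le2\capa_{T_0}(U)$, we get $\capa_G(U)=O(r\,\capa_H(U))$ for every $U$.

Now apply Lemma~\ref{lem:near} to $H$. In $n\log^{O(1)}n$ time it returns a tree with total stretch $O(n\log^2n)$ in $H$, and this is a spanning tree of $G$. By~\eqref{eq:cuts}, its total stretch in $G$ is $O(rn\log^2n)=O(m\log n)$.
\end{proof}

\end{document}
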